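\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hs}{\mathscr{H}}

\title{Exact tests for reversible Markov chains\\ and rapid mixing on Euler tours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given its sufficient statistic, the path of a reversible Markov chain is a uniform Euler tour of an undirected graph. We define a Markov chain on these tours and prove that, for every graph, its relaxation time is at most the number of edges. It follows that the Euler tours of an undirected graph can be sampled and approximately counted in polynomial time, and that Kotzig's segment-reversal chain mixes rapidly. The theorem also covers reversible chains of higher and variable order, for which it gives exact tests of the order in polynomial time.
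\end{abstract}

\section{Introduction}\label{sec1}

A model with many unknown parameters can be tested exactly by conditioning on a sufficient statistic. For a Markov chain, the conditional law given the transition counts is uniform on the Euler tours of a directed graph. These are counted by a determinant \cite{Whittle} and are easy to sample \cite{KMUW}, so exact tests of the order are available \cite{BM}. For a reversible chain, the sufficient statistic adds the count of each transition to that of its reversal. This statistic underlies the conjugate priors of Diaconis and Rolles \cite{DR} and, for chains with memory, of Bacallado \cite{Bac}, who tests the order with Bayes factors. To calibrate such a test without relying on a prior or on asymptotics, one would like to sample from the conditional law. Already in the first-order case, this means sampling an Euler tour of an \emph{undirected} graph. Counting these tours is \#P-complete \cite{BW}. Whether they can be sampled or approximately counted in polynomial time is a long-standing problem \cite{TV,BW,GS}.

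We solve this problem with a Markov chain whose spectral gap has the best possible order. We begin by defining the chain in a setting that includes processes with memory. Section~\ref{sec2} describes how its moves act on circuits, and Section~\ref{sec3} derives the spectral gap from this description. Section~\ref{sec4} gives the consequences for sampling and counting. In Section~\ref{sec5}, we construct exact tests for reversible chains of fixed or variable order.

\begin{defn}\label{system}
A \emph{port system} consists of $N$ edges, each with two ends called \emph{ports}. Every port has a \emph{type}, taken from a set with an involution $v\mapsto v^*$. A \emph{pairing} is a partition of the $2N$ ports into pairs such that the partner of a port of type $v$ has type $v^*$. Following edges and pairs alternately decomposes the system into \emph{circuits}. A \emph{tour} is a pairing with a single circuit. The set of tours is denoted $\T$ and is assumed to be nonempty.
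\end{defn}

In an undirected multigraph, let the type of a port be its vertex, and let $v^*=v$. Then $\T$ is the set of Euler tours, up to starting point and direction of travel, the two ends of a loop being distinguished. A directed graph is obtained by giving each vertex an incoming and an outgoing type, exchanged by the involution. For a reversible chain of order $r$, the types will be words of length $r$, and $v^*$ will be $v$ read backward, as in \cite{Bac,BST}.

If $p$ and $q$ are ports of the same type, the \emph{switch} $s=(p\,q)$ maps a pairing $\sigma$ to the pairing $s\sigma$ in which $p$ and $q$ have changed places. When $p=q$, we call it the \emph{null switch}. A \emph{random switch} is drawn by choosing $p$ uniformly among all ports, and then $q$ uniformly among the ports of the same type, $p$ included.

\begin{defn}\label{chain}
The \emph{switch--repair chain} on $\T$ moves as follows. Apply a random switch to the current tour. To the resulting pairing, apply a second random switch, conditioned to produce a tour.
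\end{defn}

The conditioning event has positive probability, because the first switch can be undone. Our main result holds with no assumption on the degrees or the geometry of the system.

\begin{theorem}\label{main}
In every port system with $N$ edges, the transition matrix $K$ of the switch--repair chain is symmetric and irreducible. Apart from the simple eigenvalue $1$, its eigenvalues lie in $[0,1-1/N]$.
\end{theorem}

Earlier results for undirected graphs concern special classes, such as generalized series-parallel graphs \cite{CCM}, or the different problem of Eulerian orientations \cite{MW}. Tetali and Vempala \cite{TV} studied Kotzig's chain on graphs of small degree. For directed graphs, a walk that flips one vertex and then repairs the tour appears in a preprint of Anari \cite{Anari}, which we cite from memory; its analysis uses determinants. Finally, the tours of a $4$-regular graph are the common bases of two matroids \cite{BT}, so an approximation scheme for common bases would give another route to approximate counting. We recall that such a scheme was announced in 2026, but have not verified this. Our argument does not use it, and to our knowledge the spectral bounds proved here are new.

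\section{Switches and circuits}\label{sec2}

Let $\sigma$ be a pairing, and write $\sigma(p)$ for the partner of $p$. Choose a direction of travel on each circuit. Set $\varepsilon(p)=0$ if the edge of $p$ is entered through $p$, and $\varepsilon(p)=1$ if it is left through $p$. Partners have opposite values of $\varepsilon$. The effect of one switch is classical \cite{Kotzig}.

\begin{lem}\label{one}
Let $p\neq q$ be ports of the same type. The switch $(p\,q)$ affects only the circuits through $p$ and $q$, in the following way.
\begin{enumerate}
\item[(a)] If these circuits are different, they are merged. A direction of travel on the new circuit is obtained by keeping the directions of all edges if $\varepsilon(p)=\varepsilon(q)$, and by reversing the edges of one of the two circuits otherwise.
\item[(b)] If $p$ and $q$ lie on one circuit and $\varepsilon(p)=\varepsilon(q)$, it is split in two.
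\item[(c)] If $p$ and $q$ lie on one circuit and $\varepsilon(p)\neq\varepsilon(q)$, its edges still form one circuit.
\end{enumerate}
\end{lem}

\begin{proof}
If $\varepsilon(p)=\varepsilon(q)$, partners still have opposite values after the switch. The permutation that sends each edge to its successor is multiplied by a transposition, which merges two cycles or splits one. This proves (b) and the first case of (a). The second case follows by reversing one circuit beforehand. In (c), nothing changes if $p$ and $q$ are partners. Otherwise, say $\varepsilon(p)=1$. The circuit reads $p,\sigma(p),\ldots,\sigma(q),q,\ldots$ before the switch and $p,\sigma(q),\ldots,\sigma(p),q,\ldots$ after it, with the middle segment reversed.
\end{proof}

The next proposition describes all the ways to reach a tour in two switches. Together with irreducibility, it is the only property of tours that the spectral bound requires.

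\begin{prop}\label{two}
Let $\sigma$ be a pairing that is not a tour. The switches, including the null switch, can be given labels $\chi(s)$, possibly equal to $0$, so that for all $s$ and $t$,
\[
ts\sigma\in\T\quad\Longleftrightarrow\quad \chi(s)\mbox{ and }\chi(t)\mbox{ are nonzero and distinct.}
\]
\end{prop}

\begin{proof}
A switch changes the number of circuits by at most one. If $\sigma$ has four or more circuits, we may therefore take $\chi=0$.

Suppose $\sigma$ has three circuits. If $p$ and $q$ lie on different circuits, label $(p\,q)$ by this unordered pair of circuits. Give all other switches the label $0$. We reach a tour if and only if $s$ merges two circuits and $t$ merges the result with the third, which is the stated condition.

Suppose now that $\sigma$ has two circuits, numbered $0$ and $1$, and let $\kappa(p)$ be the number of the circuit through $p$. We use labels in $\mathbb{F}_2^2$. The null switch has label $(0,1)$, and for $p\ne q$,
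\[
\chi(p\,q)=\bigl(\kappa(p)+\kappa(q),\ \varepsilon(p)+\varepsilon(q)\bigr).
\]
Write $\chi(t)=(a,b)$ and apply Lemma~\ref{one}.
\begin{itemize}
\item If $\chi(s)=(0,0)$, then $s\sigma$ has three circuits, and $ts\sigma$ is not a tour.
\item If $\chi(s)=(0,1)$, then $s\sigma$ has two circuits, with the same edge sets as before. So $ts\sigma$ is a tour if and only if $a=1$.
\item If $\chi(s)=(1,\delta)$, then $s\sigma$ is a tour, with directions $\varepsilon+\delta\kappa$. It remains a tour after $t$ if and only if $t$ is null or its two ports have different directions. In terms of the label, this says $b+\delta a=1$.
\end{itemize}
In each case, $ts\sigma$ is a tour if and only if $\chi(s)$ and $\chi(t)$ are linearly independent. Over $\mathbb{F}_2$, this means that they are nonzero and distinct.
\end{proof}

\begin{prop}\label{irreducible}
The matrix $K$ is symmetric, positive semidefinite and irreducible.
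\end{prop}

\begin{proof}
Let $Q$ be the transition matrix of one random switch on the set of all pairings. It is symmetric, because switches are involutions. The first two claims follow from
\begin{equation}\label{kernel}
K(\pi,\pi')=\sum_{\sigma:\,Q(\sigma,\T)>0}\frac{Q(\sigma,\pi)\,Q(\sigma,\pi')}{Q(\sigma,\T)}.
\end{equation}

Fix a target tour $\pi'$. If $\sigma$ is a pairing with $\sigma(p)\ne\pi'(p)$, the switch of $\sigma(p)$ and $\pi'(p)$ creates the pair $\{p,\pi'(p)\}$ and destroys no pair of $\pi'$. Apply such a switch to a tour $\pi\neq\pi'$. If the result $\sigma$ is a tour, follow it by the null switch. Otherwise $\sigma$ has two circuits. Since $\pi'$ is a tour, some pair $\{q,\pi'(q)\}$ has a port on each of them. The switch of $\sigma(q)$ and $\pi'(q)$ then merges the circuits, again destroying no pair of $\pi'$. In both cases, one step of the chain has increased the number of pairs shared with $\pi'$.
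\end{proof}

\section{From random transpositions to the spectral gap}\label{sec3}

A standard way to bound the spectral gap of a generator $L$ is to compare $\|LF\|^2$ with $\langle F,LF\rangle$; see \cite{BCDP}, and \cite{Caputo} for the reduction to triples of sites. For random transpositions, the comparison reduces to subgroups of order $4$ and $6$. We will show that it survives the restriction to tours, provided $F$ is extended off the set of tours by averaging twice. The labels of Proposition~\ref{two} play the role that the parallel classes of a rank-two matroid play in the work of Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}.

Let $B_0,\ldots,B_k$ be disjoint, nonempty finite sets, and let $G$ be the product of their symmetric groups. In this section, $s$ and $t$ range over the transpositions in $G$. If $s$ is a transposition of $B_i$, put $d_s=|B_i|$. Fix weights $\lambda_s$ that depend only on $i$ and satisfy
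\begin{equation}\label{weights}
\lambda_s d_s\geq 1.
\end{equation}

\begin{defn}\label{repair}
A nonempty set $\Omega$ of even permutations in $G$ has the \emph{repair property} if, for every even $x\notin\Omega$, the transpositions can be given labels $\chi_x(s)$ such that $tsx\in\Omega$ if and only if $\chi_x(s)$ and $\chi_x(t)$ are nonzero and distinct.
\end{defn}

Fix such a set and its labels. For $f:G\to\mathbb{R}$, write $\nabla_sf(x)=f(x)-f(sx)$. Given $F:\Omega\to\mathbb{R}$, extend it to a function $f$ on $G$, first to the odd permutations and then to the remaining even ones, by requiring
\begin{align}
\sum_{s:\,sx\in\Omega}\lambda_s\nabla_sf(x)&=0\qquad\mbox{for $x$ odd},\label{odd}\\
\sum_{s:\,\chi_x(s)\neq0}\lambda_s\nabla_sf(x)&=0\qquad\mbox{for $x$ even, }x\notin\Omega.\label{even}
\end{align}
Each equation defines $f(x)$ as a weighted average of values already assigned. If the sum is empty, set $f(x)=0$. Now let
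\[
LF(x)=\sum_s\lambda_s\nabla_sf(x),\qquad x\in\Omega.
\]
Inner products are taken with respect to counting measure on $\Omega$. If $f'$ is the extension of another function $F'$, equation \eqref{odd} gives $\sum_{x\in\Omega}\sum_s\lambda_sf'(sx)\nabla_sf(x)=0$. Therefore
\begin{equation}\label{form}
\langle F',LF\rangle=\sum_{x\in\Omega}\sum_s\lambda_s\nabla_sf'(x)\nabla_sf(x),
\end{equation}
and $L$ is symmetric and positive semidefinite.

\begin{theorem}\label{bochner}
If $\Omega$ has the repair property, then $\|LF\|^2\geq\langle F,LF\rangle$ for every $F$. In consequence, every nonzero eigenvalue of $L$ is at least $1$.
\end{theorem}

\begin{proof}
For $s\neq t$, let $G_{s,t}$ be the subgroup generated by $s$ and $t$. Call an ordered triple $(x,s,t)$, with $x\in G$ and $s\neq t$, \emph{active} if the coset $G_{s,t}\,x$ meets $\Omega$. We estimate
\[
M=\sum_{(x,s,t)\ \mathrm{active}}\lambda_s\lambda_t\,\nabla_sf(x)\,\nabla_tf(x)
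\]
in two ways.

First, fix $x$ and write $a_s=\lambda_s\nabla_sf(x)$. There are three cases.

(i) If $x\in\Omega$, every triple $(x,s,t)$ is active. The contribution of $x$ is $(LF(x))^2-\sum_sa_s^2$.

(ii) Suppose $x$ is even and $x\notin\Omega$. The even elements of $G_{s,t}\,x$ are $x$, $tsx$ and $stx$, the last two possibly equal. So the triple is active if and only if $\chi_x(s)$ and $\chi_x(t)$ are nonzero and distinct. For each nonzero label $c$, let $m_c$ be the sum of $a_s$ over the transpositions with that label. By \eqref{even}, the contribution of $x$ is
\[
\Bigl(\sum_cm_c\Bigr)^2-\sum_cm_c^2=-\sum_cm_c^2\leq0.
\]

(iii) Suppose $x$ is odd, and let $I=\{s:sx\in\Omega\}$. We claim that the triple is active if and only if $s\in I$ or $t\in I$. Indeed, with $y=sx$, the even elements of the coset are $y$, $tsy=tx$ and $sty$. If $y\notin\Omega$, the repair property at $y$ shows that $tsy$ and $sty$ are both in $\Omega$ or both outside it. This proves the claim. By \eqref{odd}, the contribution of $x$ is
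\[
\Bigl(\sum_{s\in I}a_s\Bigr)^2-\sum_{s\in I}a_s^2+2\sum_{s\in I}a_s\sum_{t\notin I}a_t=-\sum_{s\in I}a_s^2 .
\]

Every edge $\{x,sx\}$ with $x\in\Omega$ has produced one negative square in (i) and the same square in (iii). Hence
\begin{equation}\label{upper}
M\leq\|LF\|^2-2\sum_{x\in\Omega}\sum_s\lambda_s^2\,(\nabla_sf(x))^2 .
\end{equation}

Second, group the active triples by their coset, which also determines the subgroup $G_{s,t}$. If $s$ and $t$ commute, the coset is a square, and its eight triples contribute
\[
2\lambda_s\lambda_t\bigl(f(x)-f(sx)-f(tx)+f(stx)\bigr)^2\geq0.
\]
Otherwise $G_{s,t}$ is the symmetric group on three points of some $B_i$. Its three transpositions have a common weight $\lambda$, any two of them generate it, and they make the coset a complete bipartite graph $K_{3,3}$. The Laplacian $\Delta$ of this graph has eigenvalues $0$, $3$ and $6$. With inner products taken on the coset, its triples contribute
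\[
\lambda^2\bigl(\|\Delta f\|^2-2\langle f,\Delta f\rangle\bigr)\geq\lambda^2\langle f,\Delta f\rangle
=\lambda^2\sum_{\{y,z\}}(f(y)-f(z))^2,
\]
where the last sum is over the nine edges. An edge $\{x,sx\}$ with $x\in\Omega$ lies in $d_s-2$ cosets of this kind, one for each choice of the third point, and all of them meet $\Omega$. Thus
\begin{equation}\label{lower}
M\geq\sum_{x\in\Omega}\sum_s(d_s-2)\lambda_s^2\,(\nabla_sf(x))^2 .
\end{equation}
Combining \eqref{upper} and \eqref{lower}, and then using \eqref{weights} and \eqref{form}, we obtain
\[
\|LF\|^2\geq\sum_{x\in\Omega}\sum_sd_s\lambda_s^2\,(\nabla_sf(x))^2\geq\langle F,LF\rangle.\qedhere
\]
\end{proof}

To apply this to tours, we represent the null switch by an extra transposition that only changes parity. Adding a parity coordinate is a familiar device in the theory of delta-matroids.

\begin{proof}[Proof of Theorem~\ref{main}]
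Let $B_1,\ldots,B_k$ be the sets of ports of each type that occurs, and let $B_0$ be an auxiliary set with two elements. The group $G$ acts on pairings by permuting ports, the transposition of $B_0$ acting as the null switch. Let $\lambda_s$ be $N$ times the probability that a random switch equals $s$. Then $\lambda_s=1/d_s$ for a transposition of ports, and $\lambda_s=k/2$ for the null switch. So \eqref{weights} holds, and $\sum_s\lambda_s=N$.

Fix a tour $\pi_0$, and let
\[
\Omega=\{x\in G: x\mbox{ is even and }x\pi_0\in\T\}.
\]
By Proposition~\ref{two}, this set has the repair property. The map $x\mapsto x\pi_0$ sends $\Omega$ onto $\T$, because the chain is irreducible and each step consists of two switches.

For $\varphi:\T\to\mathbb{R}$, put $F(x)=\varphi(x\pi_0)$. If $x\in\Omega$, equation \eqref{odd} says that $f(sx)$ is the expected value of $\varphi$ after the second half of a step whose first half led to $sx\pi_0$. Therefore
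\[
LF(x)=N\,\bigl((I-K)\varphi\bigr)(x\pi_0).
\]
If $\theta\neq1$ is an eigenvalue of $K$, then $N(1-\theta)$ is a nonzero eigenvalue of $L$. Theorem~\ref{bochner} gives $\theta\leq1-1/N$. The remaining assertions follow from Proposition~\ref{irreducible}.
\end{proof}

\begin{rmk}
The order $1/N$ cannot be improved. Take an undirected graph made of two cycles with one common vertex. It has two tours, and only switches at the common vertex have any effect. The first switch is made there with probability $2/N$. If it is not, the second is made there with probability at most $4/N$. The spectral gap is therefore at most $12/N$.
\end{rmk}

\begin{rmk}
Theorem~\ref{bochner} also applies to every \emph{even delta-matroid} \cite{Bouchet}. After a translation, this is a family $\Omega$ of subsets of even size of a finite set, such that for $A,A'\in\Omega$ and $l\in A\triangle A'$ there is $m\in A\triangle A'$, $m\neq l$, with $A\triangle\{l,m\}\in\Omega$. Identify subsets with elements of $G$, taking all $|B_i|=2$ and $\lambda_s=1/2$.

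For an even set $x\notin\Omega$, join $i$ to $j$ when $x\triangle\{i,j\}\in\Omega$. If $\{i,j\}$ and $\{h,l\}$ are disjoint edges of this graph, the exchange axiom with $A=x\triangle\{h,l\}$ and $A'=x\triangle\{i,j\}$ shows that $h$ is joined to $i$ or $j$. So nonadjacency is an equivalence relation on the nonisolated points, which is the repair property.

Now join two members of $\Omega$ when they differ in two elements. This graph is connected by the exchange axiom. Let $\mathcal{A}\subseteq\Omega$. For each odd set $y$ at distance one from $\Omega$, let $a_y$ and $b_y$ count its neighbors in $\mathcal{A}$ and in $\Omega\setminus\mathcal{A}$. The number of edges leaving $\mathcal{A}$ is
\[
\frac12\sum_ya_yb_y\geq\sum_y\frac{a_yb_y}{a_y+b_y}=2\langle\mathbf{1}_{\mathcal{A}},L\mathbf{1}_{\mathcal{A}}\rangle
\geq\frac{2|\mathcal{A}|\,|\Omega\setminus\mathcal{A}|}{|\Omega|}\geq\min(|\mathcal{A}|,|\Omega\setminus\mathcal{A}|).
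\]
This proves the expansion conjecture of Mihail and Vazirani (see \cite{FM}) for the polytopes of even delta-matroids. The case of matroids is due to \cite{ALOV}.
\end{rmk}

\section{Sampling and counting Euler tours}\label{sec4}

In this section, we are given a port system with $N\geq2$ edges and one of its tours. In a connected undirected graph with even degrees, a first tour can be found in linear time. Let $D\leq2N$ be the largest number of ports of one type.

\begin{theorem}\label{sampling}
From any initial tour, the law of the switch--repair chain after $\ell$ steps is within $\eta$ of uniform in total variation, provided
\[
\ell\geq\tfrac12N^2\log D+N\log(1/\eta).
\]
Each step takes $O(N)$ arithmetic operations and random draws.
\end{theorem}

\begin{proof}
By Theorem~\ref{main} and the Cauchy--Schwarz inequality, the distance is at most $|\T|^{1/2}(1-1/N)^\ell$. Choosing partners one at a time shows that $|\T|\leq D^N$.

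After the first switch, the pairing has one or two circuits. Traverse them, marking each port with its direction in the first case and with its circuit in the second. By Lemma~\ref{one}, the switch $(p\,q)$ produces a tour if and only if the marks of $p$ and $q$ differ, or $p=q$ and there is one circuit. Count the marks within each type. Draw $p$ with probability proportional to the fraction of ports $q$ of its type that succeed, and then draw one of these uniformly.
\end{proof}

The passage from sampling to counting follows Jerrum, Valiant and Vazirani \cite{JVV}.

\begin{theorem}\label{counting}
There is a randomized algorithm that, given $\eta,\delta\in(0,1)$, estimates $|\T|$ with relative error at most $\eta$, with probability at least $1-\delta$, in time polynomial in $N$, $1/\eta$ and $\log(1/\delta)$. In particular, the number of Euler tours of an undirected graph has a fully polynomial randomized approximation scheme.
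\end{theorem}

\begin{proof}
Suppose $\{p,q\}$ is a pair in some tour. As $N\geq2$, its ports belong to different edges. \emph{Contract} the pair by replacing these edges with a single edge that carries their two other ports. The tours of the new system correspond bijectively to the old tours containing $\{p,q\}$.

Fix $p$, draw $n$ independent uniform tours, and contract $p$ with its most frequent partner. Let $\hat\rho\geq1/(2N)$ be the frequency of this partner and $\rho$ its true probability. One of the samples provides a tour of the contracted system, so we can repeat the procedure. After $N-1$ stages, one edge and one tour remain. Hence $|\T|=\prod_i\rho_i^{-1}$, and we output $\prod_i\hat\rho_i^{-1}$.

By Hoeffding's inequality, for a suitable $n=O(N^4\eta^{-2}\log(N/\delta))$, all partner frequencies at all stages are within $\eta/(4N^2)$ of their probabilities, except with probability $\delta/2$. On this event, $|\rho_i/\hat\rho_i-1|\leq\eta/(2N)$ for each $i$, and the relative error of the product is at most $\eta$. Replacing each uniform tour by a sample from Theorem~\ref{sampling} with error $\delta/(2nN)$ adds at most $\delta/2$ to the probability of failure.
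\end{proof}

In an undirected graph, there is an older and simpler move, due to Kotzig \cite{Kotzig}, which reverses the segment between two visits to a vertex. We define \emph{Kotzig's chain} by applying one random switch and keeping the result only if it is a tour. By Lemma~\ref{one}, its nontrivial moves are exactly these reversals.

\begin{theorem}\label{kotzig}
There is an absolute constant $c>0$ such that, on every connected undirected multigraph with even degrees and $N$ edges, Kotzig's chain has spectral gap at least $c/N^2$. From any initial tour, it is within $\eta$ of uniform after $O(N^3\log D+N^2\log(1/\eta))$ steps.
\end{theorem}

The proof, a comparison with the switch--repair chain, is given in the Appendix.

\section{Exact tests for variable-order, reversible chains}\label{sec5}

Let $\mathcal{X}$ be a finite alphabet, and write $u^*$ for the reversal of a word $u$. A \emph{block} of a word is a string of consecutive letters in it. Fix $r\geq1$ and a set $\Hs$ of nonempty words, called \emph{histories}. We assume that $\Hs$ contains every word of length $r$, is closed under reversal, and contains every word that has a block in $\Hs$.

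\begin{defn}
The \emph{reversible model with histories $\Hs$} consists of the stationary laws $P$ such that $P(u)=P(u^*)$ for every word $u$, and
\begin{equation}\label{markov}
P(ahb)\,P(h)=P(ah)\,P(hb)\qquad\mbox{for all $h\in\Hs$ and all words $a,b$}.
\end{equation}
\end{defn}

When $\Hs$ is the set of words of length at least $r$, these are the reversible Markov chains of order $r$. Other choices give the variable-order chains of Bacallado, whose Proposition~4.2 in \cite{Bac} derives the closure properties of $\Hs$ from reversibility.

Call a history a \emph{core} if none of its proper blocks is a history. Call a word a \emph{link} if it contains exactly two occurrences of cores, one as a prefix and the other as a suffix. Both classes are closed under reversal. No occurrence of a core can contain another, so the occurrences in a word are ordered in the same way by their left and their right endpoints.

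Let $x$ be an observed word of length $n\geq r$. List its cores in order as $h_0,\ldots,h_m$, and let $e_i$ be the link that extends from $h_{i-1}$ to $h_i$. Let $\alpha$ be the prefix of $x$ ending with $h_0$, and $\omega$ the suffix beginning with $h_m$. For each class $\{e,e^*\}$, let $C\{e,e^*\}$ be the number of $i$ such that $e_i$ belongs to it. Define
\[
S(x)=(\alpha,\omega,C),\qquad\mathcal{F}(x)=\{y:S(y)=S(x)\}.
\]
For a chain of order $r$, the words $\alpha$ and $\omega$ are the initial and final states, and $C$ records the symmetrized transition counts of \cite{Bac}.

\begin{prop}\label{fiber}
Under every law in the model, and every mixture of such laws, the conditional distribution of $X=X_1\cdots X_n$ given $S(X)=S(x)$ is uniform on $\mathcal{F}(x)$. Furthermore, there is a port system with $N=m+1\leq n$ edges and an explicit map from its tours onto $\mathcal{F}(x)$, under which all words have the same number of preimages.
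\end{prop}

\begin{proof}
Each of $h_0,\ldots,h_m$ is counted twice when we list the ends of the links, the end of $\alpha$ and the beginning of $\omega$. So $S(x)$ determines the multiset of classes $\{h_i,h_i^*\}$, and hence also the length of $x$. If some $P(h_i)=0$, then $P$ vanishes on $\mathcal{F}(x)$. Otherwise, repeated use of \eqref{markov} gives
\[
P(x)=P(\alpha)P(\omega)\,\frac{\prod_{i=1}^mP(e_i)}{\prod_{i=0}^mP(h_i)},
\]
which by reversibility depends only on $S(x)$. This proves the first statement.

For $1\leq i\leq m$, create an edge $i$ with a first port of type $h_{i-1}$ and a second port of type $h_i^*$. Add an edge $0$ with a first port of type $h_m$ and a second port of type $h_0^*$. Given a tour, start by crossing edge $0$ from its first port to its second. Then read $e_i$ when edge $i$ is crossed from first port to second, and $e_i^*$ when it is crossed the other way. In both cases, the type of the entry port is the initial core of the link read, and the type of the exit port is the reversal of its final core. The pairing rule therefore says that each link begins with the core on which the previous one ends, the first beginning with $h_0$ and the last ending with $h_m$. Overlapping $\alpha$, these links and $\omega$ along their common cores produces a word $y$.

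There is no further occurrence of a core in $y$. Such an occurrence would precede the first listed one, follow the last, or fall between two consecutive ones. It would then lie inside $\alpha$, $\omega$ or a single link, which is impossible. Thus $y\in\mathcal{F}(x)$.

Conversely, a tour that spells a given $y\in\mathcal{F}(x)$ is specified by assigning the edges of each class to the positions of that class in $y$, and choosing a direction for each palindromic link. If $b$ of the $e_i$ are palindromes, the number of such tours is
\begin{equation}\label{mult}
2^b\prod_{\{e,e^*\}}C\{e,e^*\}!\,,
\end{equation}
which does not depend on $y$.
\end{proof}

\begin{rmk}
The probability of the observed statistic is $P(x)\,|\mathcal{F}(x)|$, and $|\mathcal{F}(x)|$ is $|\T|$ divided by \eqref{mult}. Theorem~\ref{counting} thus provides an approximate substitute for Whittle's formula \cite{Whittle} in the reversible case.
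\end{rmk}

Let $\Phi$ be any test statistic, for example a Bayes factor of \cite{Bac} in favor of a model with longer memory. Its conditional $p$-value is
\[
p(x)=\frac{|\{y\in\mathcal{F}(x):\Phi(y)\geq\Phi(x)\}|}{|\mathcal{F}(x)|}.
\]
Fix one port system for each value of $S$, regard $\Phi$ as a function on its tours, and choose $\pi$ uniformly among the tours that spell the data $X$. Following Besag and Clifford \cite{BC}, run the switch--repair chain for $\ell$ steps from $\pi$ to reach $\pi'$. From $\pi'$, make $J$ independent runs of $\ell$ steps, ending at $\pi_1,\ldots,\pi_J$, and set
\[
\hat p=\frac{1+|\{j:\Phi(\pi_j)\geq\Phi(X)\}|}{J+1}.
\]
Their construction has the correct level for any $\ell$, but it can have little power if the chain mixes slowly. Part (b) below rules this out. Part (c) shows that, under the null hypothesis, a number of steps linear in the sample size is enough to estimate $p(X)$.

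\begin{theorem}\label{test}
The following hold for every alphabet, set of histories $\Hs$ and statistic $\Phi$.
\begin{enumerate}
\item[(a)] Under every law in the model, $\Pr(\hat p\leq a)\leq a$ for all $a\in[0,1]$.
\item[(b)] If $\ell\geq\frac12n^2\log(2n)+n\log(J/\eta)$, then for every observed word $x$, the words spelled by $\pi_1,\ldots,\pi_J$ are jointly within $\eta$ in total variation of independent uniform samples from $\mathcal{F}(x)$. Against any alternative, the power is therefore within $\eta$ of that of the test based on such samples.
\item[(c)] Let $\bar p$ be the fraction of the first $\ell$ steps of a single run from $\pi$ at which $\Phi\geq\Phi(X)$. Under every law in the model, and for every integer $k\geq1$,
\[
\Pr\bigl(|\bar p-p(X)|>2/k\bigr)\leq k^3n/\ell .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Condition on $S(X)$. Under the model, $\pi$ is uniform on $\T$ by Proposition~\ref{fiber}. Since $K$ is symmetric, $\pi,\pi_1,\ldots,\pi_J$ are independent and identically distributed given $\pi'$. They are therefore exchangeable, which proves (a). For (b), condition on $\pi'$ and apply Theorem~\ref{sampling} to each run, with error $\eta/J$.

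In (c), the run is stationary. By Theorem~\ref{main}, the fraction of time it spends in any fixed set has variance at most $\frac14\cdot2N/\ell$. The nonempty sets $\{\Phi\geq z\}$ are nested. For each $j\leq k$, select the smallest and the largest of them with uniform measure in $((j-1)/k,j/k]$, if there are any. By Chebyshev's inequality, the frequencies of all the selected sets are within $1/k$ of their measures, except with probability at most $2k\cdot k^2N/(2\ell)$. Every nonempty set $\{\Phi\geq z\}$ lies between two selected sets whose measures differ by at most $1/k$. Its frequency is then within $2/k$ of its measure, and we may take $z=\Phi(X)$.
\end{proof}

\section{Conclusions}\label{sec6}

The conditional law of a reversible Markov chain given its symmetrized counts can be sampled in polynomial time, whatever the alphabet and the length of memory. The same result gives polynomial-time sampling and approximate counting of Euler tours in undirected graphs. The proof uses only the way in which two switches can restore a tour, and Theorem~\ref{bochner} applies to any other set of permutations with this property.

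The bound on the relaxation time of the switch--repair chain is sharp up to a constant. We have not shown that the other bounds are. In particular, we do not know whether $O(N\log N)$ steps suffice from the worst initial tour, or whether Kotzig's chain also has a spectral gap of order $1/N$. On the statistical side, we have treated a single trajectory. Several trajectories of prescribed lengths impose constraints that our moves do not preserve.

\appendix
\section*{Appendix}

We use the theorem of Kotzig \cite{Kotzig}, in the general form of Abrham and Kotzig \cite{AK}: any two Euler tours of a connected undirected graph with even degrees are related by a sequence of reversals of closed segments. Subdividing edges shows that this holds with multiple edges and loops.

\begin{proof}[Proof of Theorem~\ref{kotzig}]
Let $K_0$ be the transition matrix of Kotzig's chain, which is symmetric. Let $\nu(s)$ be the probability that a random switch equals $s$. A nonnull switch at a vertex $v$ of degree $d_v$ has $\nu(s)=1/(Nd_v)$. In a tour, half of the ports at each vertex have each direction. By Lemma~\ref{one}, $K_0$ holds with probability at least $1/2$, so its eigenvalues are nonnegative. For $\varphi:\T\to\mathbb{R}$, put
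\[
\mathcal{E}=\sum_{\pi,\pi'}K(\pi,\pi')(\varphi(\pi)-\varphi(\pi'))^2,
\]
and define $\mathcal{E}_0$ in the same way from $K_0$. By Theorem~\ref{main}, the bound on the gap will follow from $\mathcal{E}\leq AN\mathcal{E}_0$, with $A$ an absolute constant. The bound on the number of steps then follows as in Theorem~\ref{sampling}.

We first check that $Q(\sigma,\T)\geq1/N$ whenever this quantity is positive. If $\sigma$ is a tour, it is at least $1/2$. Otherwise $\sigma$ has two circuits, and some vertex has $a\geq2$ ports on one and $b\geq2$ on the other. The merging switches at this vertex have total probability $ab/(N(a+b))\geq1/N$. By \eqref{kernel},
\begin{equation}\label{compare}
\mathcal{E}\leq N\sum_{\pi\in\T}\ \sum_{s,t:\,ts\pi\in\T}\nu(s)\nu(t)\bigl(\varphi(\pi)-\varphi(ts\pi)\bigr)^2 .
\end{equation}
The terms in which $s$ or $t$ is null add up to at most $2\mathcal{E}_0$, before multiplication by $N$.

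For any other term, let $U$ consist of the ports of $s$ and $t$ and their partners in $\pi$. Then $|U|\leq8$, and $\pi$ and $ts\pi$ agree outside $U$. Contracting all pairs outside $U$ leaves a multigraph with at most four edges and at most $105$ pairings. Kotzig's theorem for this multigraph and the Cauchy--Schwarz inequality give
\[
\bigl(\varphi(\pi)-\varphi(ts\pi)\bigr)^2\leq105\sum_{(\rho,u)}\bigl(\varphi(\rho)-\varphi(u\rho)\bigr)^2 .
\]
Here $\rho$ ranges over the tours that agree with $\pi$ outside $U$, and $u$ over the switches within $U$ such that $u\rho$ is a tour different from $\rho$.

Now fix $(\rho,u)$, with $u$ at the vertex $v$. We bound the total weight $\nu(s)\nu(t)$ of the triples $(\pi,s,t)$ for which it appears. One of $s$ and $t$ must be at $v$. Let the other be at $w$, possibly equal to $v$. The set $U$ consists of the two pairs of $\rho$ changed by $u$ and at most two further pairs of $\rho$ at $w$, so there are at most $d_w^2$ choices for it. Given $U$, there are at most $A_1=105\cdot28^2$ triples $(\pi,s,t)$. The total weight is therefore at most
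\[
A_1\sum_w\frac{d_w^2}{N^2d_vd_w}=\frac{2A_1}{Nd_v}=2A_1\nu(u),
\]
because the degrees sum to $2N$. Substituting in \eqref{compare} gives $\mathcal{E}\leq(2+210A_1)N\mathcal{E}_0$.
\end{proof}

\end{document}
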